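# An embedded flexible polyhedron in four-dimensional space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a polyhedral 3-sphere that is embedded in $\mathbb R^4$ and flexes. The construction also works in hyperbolic 4-space and in arbitrarily small balls of the 4-sphere. This settles the first open case of the existence problem for embedded flexible polyhedra in Euclidean and hyperbolic spaces of dimension greater than three. The proof uses no computer calculation.

## 1. Introduction

A *polyhedron* in an $n$-dimensional space of constant curvature is a map from a closed triangulated $(n-1)$-manifold that takes each simplex to a nondegenerate geodesic simplex. It is *embedded* if the map is injective. It is *flexible* if its vertices can move continuously with all edge lengths fixed and some dihedral angle changing.

**Previous results.** In $\mathbb R^3$, Bricard [2] found self-intersecting flexible octahedra, and Connelly [3] found the first embedded flexible polyhedron. Gallet, Grasegger, Legerský and Schicho [10] found an embedded one with eight vertices.

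Walz and Stachel constructed self-intersecting examples in $\mathbb R^4$ (see [8]). Gaifullin [5] constructed self-intersecting flexible cross-polytopes in all dimensions and all three geometries; see also Stachel [14]. In dimensions $n\ge4$, embedded examples have been known only in spheres. The best result is Gaifullin's [6], which gives embedded flexible cross-polytopes in an open hemisphere, close to its equator. Whether embedded flexible polyhedra exist in $\mathbb R^n$ or $\mathbb H^n$ for any $n\ge4$ is recorded as open in [6, 7, 9].

**Theorem.** *There is an embedded flexible polyhedron in $\mathbb R^4$ that is PL homeomorphic to the 3-sphere. Such polyhedra also exist in $\mathbb H^4$ and $\mathbb S^4$, with arbitrarily small diameter.*

We do not settle dimensions $n\ge5$, and we do not estimate the number of vertices.

**Method.** We use the idea behind Lander's construction of paper tori [12], which builds on Doyle and Schwartz [4]. Start from a configuration collapsed into a hyperplane and lift its vertices at constant speeds. All the lifts are affinely equivalent, so a single picture certifies embeddedness at every small height, with room for a correction. Here the correction comes from exact identities between rotations. The implicit function theorem is used to close up the ends of the polyhedron.

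Our polyhedron has a top and a bottom. As in [3], the rigid pieces of the bottom can be bulged out of the way, but its hinges cannot. So the top must pass above the hinges of the bottom. Section 5 builds a surface in $\mathbb R^3$ that does this, and that has only one layer wherever it dips below the bottom. Section 6 multiplies this surface by an interval and closes the ends by means of extra hinges. Thin pleats lift the dips over those hinges.

## 2. Bodies and hinges

Write points of $\mathbb R^{d+1}$ as $(x,z)$, with $z$ vertical. For affine functions on $\mathbb R^d$ put $\langle a,b\rangle=\nabla a\cdot\nabla b$. A *hinge* is a nonconstant affine function $a$, and $|a|$ is its *speed*. Let $R_a(t)$ be the reflection in $z=0$ followed by the reflection in $z=ta(x)/2$. It is a rotation about $\{a=z=0\}$.

Form the Clifford algebra of affine functions, with $a^2=|a|^2$, and adjoin a central variable $\tau$. A *body* is a product
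$$P=(\tau+a_1)\cdots(\tau+a_k).$$
Two products are identified if they agree after multiplication by scalar factors $\tau^2-c^2$. Since $(\tau+a)(\tau-a)=\tau^2-|a|^2$, the bodies form a group. We say that $P$ is *joined by the hinge $a$* to $P[a]=P(\tau+a)$. Put
$$f_P=a_1+\dots+a_k,\qquad g_P(t)=R_{a_1}(t)\cdots R_{a_k}(t).$$

Both depend only on the body. For $f_P$, compare second coefficients. For $g_P$, adjoin the function $z$ to the Clifford algebra. Then $R_a(t)$ acts on affine functions as conjugation by $1+\frac t2za$. The homomorphism $a\mapsto iza$, $\tau\mapsto2i/t$ takes $\tau+a$ to a multiple of this element, and takes the scalar factors to nonzero scalars.

Expanding in $t$ gives
$$g_P(t)(x,t\zeta)=\bigl(x,\ t(\zeta+f_P(x))\bigr)+O(t^2).\tag{1}$$

For $|a|\ne|b|$, define the *flip*
$$\theta=\frac{|a|^2-|b|^2}{|a-b|^2},\qquad a'=\theta(a-b)-b,\qquad b'=\theta(a-b)-a.\tag{2}$$
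Equivalently, $a'=(a-b)^{-1}a(a-b)$ and $b'=(a-b)^{-1}b(a-b)$. Hence $|a'|=|a|$, $|b'|=|b|$, and
$$(\tau+a)(\tau+b')=(\tau+b)(\tau+a'),\qquad a+b'=\theta(a-b).$$
Conversely, the polynomial identity forces $(a-b)b'=b(a-b)$, and so it forces (2).

This is the Bennett flip from the theory of motion polynomials [11, 13]. The next lemma is an instance of the consistency principle of discrete differential geometry [1].

**Lemma 1.** *Fix a body $O$ and a hinge $b$. Consider the bodies $P$ that can be reached from $O$ by hinges of speed different from $|b|$. There are hinges $b_P$, with $b_O=b$, such that $b_{P[a]}$ is always obtained from $a$ and $b_P$ by the flip.*

*Proof.* We may take $O=1$. Divide, $P=(\tau+b)Q+\rho(P)$, with $\rho(P)$ independent of $\tau$. If $\rho=\rho(P)$ is invertible, put $b_P=\rho^{-1}b\rho$. Then
$$\rho(P[a])=\rho a-b\rho=\rho\,(a-b_P).$$
By induction, $\rho(P)$ is invertible, $b_P$ is a hinge of speed $|b|$, and the flip rule holds.

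Suppose that $uP=u'P'$, where $u,u'$ are coprime even real polynomials. Then $u(|b|)\rho(P)=u'(|b|)\rho(P')$, so $b_P=b_{P'}$. $\square$

We call $P^b=P[b_P]$ the *transform of $P$ by $b$, started at $O$*. Transforms of joined bodies are joined by a hinge of the same speed.

Let $a_1,\dots,a_k$ have distinct speeds. Start with $\{O\}$ and, for each $j$ in turn, adjoin the transforms by $a_j$ of all bodies obtained so far. The result is a *cube* of bodies. Opposite edges of each square face have equal speeds, so each square is a flip. Therefore a cube is determined by any one vertex and the hinges there, which we call *generators*. Its faces and its transforms are cubes, and all its hinges are linear combinations of the generators.

The *flat* of the cube is
$$\{(x,z):z=f_P(x)\text{ for every }P\text{ in the cube}\}=\{a_1=\dots=a_k=0,\ z=f_O\}.$$

## 3. Patterns and the lift

A *pattern* is an embedded triangulated hypersurface in $\mathbb R^{d+1}$ whose top simplices are labelled by bodies, subject to one condition. At any vertex where more than one label occurs, the labels belong to a cube whose flat contains the vertex.

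**Lemma 2.** *Suppose a closed pattern has two adjacent top simplices whose labels are joined by a hinge. Then its triangulation is realized by an embedded flexible polyhedron in $\mathbb R^{d+1}$.*

*Proof.* Fix $t_0>0$. At time $t$, place a vertex $(x,z)$ with incident label $P$ at
$$g_P(t)\bigl(x,\ t_0(z-f_P(x))\bigr).$$
If several labels occur, then $z=f_P(x)$, and every hinge of the cube vanishes at $x$. So the position does not depend on $P$. Each simplex moves by the isometry of its label, and the dihedral angle between the two given simplices changes.

Take $t=t_0$ and divide the vertical coordinate by $t_0$. By (1), the resulting vertices converge to those of the pattern as $t_0\to0$. Embeddedness of a finite complex is open and affinely invariant. So for small $t_0$ the polyhedron is embedded at $t=t_0$, and hence for all nearby $t$. $\square$

A *sheet* is a pattern, possibly unbounded, with a stronger property. At *every* point, the labels form a cube whose flat contains the point and whose generators have independent gradients. In particular, a facet labelled $P$ lies in the graph of $f_P$.

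Our unbounded sheets project vertically onto $\mathbb R^d$ with degree one. A facet is *overturned* if the projection reverses its orientation. Away from the projections of its overturned facets, such a sheet is a single graph.

**Persistence.** We obtain patterns by perturbing *models*. A model is an embedded triangulated hypersurface whose labels depend on parameters, with the labels around each point belonging to a cube. Suppose that, in some limit of the parameters, the distance from each vertex with several labels to the flat of its cube tends to zero. Move these vertices onto their flats. Close to the limit, this gives a pattern.

The distance tends to zero at a vertex $(x,z)$ if the following condition holds.

> $(*)$ For some $P$ in the cube, $f_P$ converges to a function with value $z$ at $x$. The generators, suitably rescaled, converge to functions that vanish at $x$ and have independent gradients.

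If the labels at every point form a cube satisfying $(*)$, we move all vertices onto their flats and obtain a sheet.

Models may be drawn in rescaled coordinates. For unbounded sheets we apply persistence in a large box and keep the boundary vertices on the faces of the box. The perturbation is $C^1$-small on each simplex.

We also use an elementary fact: if $u,v\ge0$ are PL functions on a compact polyhedron and $u$ vanishes wherever $v$ does, then $u\le Cv$ for some $C$. In particular, a height function that is positive off a subcomplex stays positive under $C^1$-small perturbations that keep it zero on the subcomplex.

## 4. Three constructions

### 4.1. Pleats

Let $0<\nu<\nu'$ and $\delta\in\mathbb R$. In the $(\sigma,z)$-plane put
$$p_1=\Bigl(-\frac\delta\nu,0\Bigr),\quad p_2=\Bigl(-\frac\delta{\nu'},\delta-\frac{\delta\nu}{\nu'}\Bigr),\quad p_3=\Bigl(\frac\delta\nu,\delta-\frac{\delta\nu'}\nu\Bigr),\quad p_4=\Bigl(\frac\delta{\nu'},0\Bigr).$$
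The *pleat* $Z(\delta;\nu,\nu')$ is the axis $z=0$ with the segment $p_1p_4$ replaced by the path $p_1p_2p_3p_4$. It is embedded, and only $p_3p_4$ is overturned.

Label the axis by $O=1$, and take $b=\delta+\nu\sigma$ and $c=\delta-\nu'\sigma$. The three new segments lie on $z=b$, $z=(\nu-\nu')\sigma$ and $z=c$. By (2), the labels $O^b,O^{bc},O^c$ make the pleat a sheet when $\delta\ne0$.

For $\delta\ge0$ and $\eta>0$, the pleat $Z(\delta;1,\nu)$ has exactly one point over $\sigma=-\eta$. Its height is
$$\max\bigl\{0,\ \min\{(\nu-1)\eta,\ \delta-\eta\}\bigr\}.\tag{3}$$

**Thin pleats.** Write the horizontal coordinates as $(\xi,y)$, put $s=\lambda y$, and let $\lambda\to\infty$. Suppose two hinges converge in the coordinates $(\xi,s)$, with $s$-slopes $\alpha,\beta$ satisfying $|\alpha|\ne|\beta|$. Then
$$\theta\to\frac{\alpha+\beta}{\alpha-\beta}.\tag{4}$$
In particular, if $a$ is independent of $s$ and $b$ is not, then $a'\to-a$ and $b'\to b-2a$.

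Let $Y$ be a sheet over $\xi$-space. Let $\Omega\subset Y$ be a compact part that is the graph of a function $f$, with no other point of $Y$ over its interior. Let $\ell,\eta$ be affine functions of $\xi$. Assume that $\delta=2(\ell-f)$ is positive inside $\Omega$ and zero on its boundary, and put $\sigma=s-\eta$.

At one label of $\Omega$, start the transforms by
$$b=\delta+\sigma,\qquad c=\delta-\nu\sigma.$$
Crossing a hinge $a$ of $Y$ changes $\delta$ by $-2a$. So in the limit the same formulas hold at every label of $\Omega$. We obtain a model from $Y\times\mathbb R$ by replacing the line through each point of $\Omega$ with $Z(\delta;1,\nu)$, raised by $f$. This model is embedded. It satisfies $(*)$ except where $\{\delta=0\}$ fails to be transverse to a stratum of $Y$.

### 4.2. Rings

On a given sheet, start a transform by $b=\kappa\varphi_O$, where $\varphi_O$ is a hinge, and let $\kappa\to0$. Then $f_{P^b}\to f_P$ and $b_P/\kappa\to\pm\varphi_P$, where
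$$\varphi_{P[a]}=\varphi_P-2\langle\varphi_P,a\rangle\,a/|a|^2.\tag{5}$$
The functions $\varphi_P$ therefore fit together into a continuous function $\varphi$ on the sheet. Replace each label $P$ by $P^b$ on $\{\varphi>0\}$. This gives a model, which satisfies $(*)$ wherever $\{\varphi=0\}$ is transverse to the strata. We call this *adding a ring*.

Successive rings can steer all the generators of a cube independently.

**Lemma 3.** *Let $a_1,\dots,a_n$ be hinges at $O$ with distinct speeds, independent of the last horizontal coordinate $y$. Fix $y_1<\dots<y_{2n}$. Transform successively by $\kappa_k(y-y_k)$, each time starting at the current transform of $O$. For small $\kappa$, the hinge $a_j$ becomes a positive multiple of*
$$a_j/|a_j|+w_j(\kappa)\,y+\gamma_j(\kappa),$$
*where $w$ and $\gamma$ are smooth and vanish at $0$. For small $\varepsilon>0$, the map $w$ vanishes and is a submersion at*
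$$\kappa^\varepsilon=\varepsilon(1,\dots,n,-1,\dots,-n).$$

*Proof.* Let $a$ have speed $\nu$ and $y$-slope $\beta$, and put $\alpha=\sqrt{\nu^2-\beta^2}$. Flipping with $b=\kappa(y-y_k)$ gives $a'=\theta a-(\theta+1)b$, where $\theta>0$. This proves the asserted form. From (2),
$$\alpha'=\frac{(\nu^2-\kappa^2)\alpha}{|a-b|^2},\qquad \nu+\beta'=\frac{(\nu-\kappa)^2(\nu+\beta)}{|a-b|^2}.$$
So $(\nu+\beta)/\alpha$ is multiplied by $(\nu-\kappa)/(\nu+\kappa)$. Since $\beta/\alpha=\sinh\log((\nu+\beta)/\alpha)$, we get
$$w_j=\sinh\sum_k\log\frac{|a_j|-\kappa_k}{|a_j|+\kappa_k}.$$
This vanishes at $\kappa^\varepsilon$. There $\partial w_j/\partial\kappa_k=-2|a_j|/(|a_j|^2-\kappa_k^2)$. Up to row factors, the first $n$ columns form an invertible Cauchy matrix. $\square$

### 4.3. Ending a pleat on a ridge

The next construction is a version of Connelly's crinkle [3]. It lets a tall pleat end on a very shallow ridge.

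Let $0<\mu<\nu<\nu'$ and $W>0$. At a body $F$ take
$$a=\mu x,\qquad b=\nu(y-W),\qquad c=-\nu'y.$$
Measure heights from $f_F$, and put $G=F[a]$. By (2),
$$f_{G^b}=\theta_b(b-a),\qquad f_{G^c}=\theta_c(c-a),$$
where
$$0<\theta_b=\frac{\nu^2-\mu^2}{\nu^2+\mu^2}<\theta_c=\frac{\nu'^2-\mu^2}{\nu'^2+\mu^2}<1.$$

The hinges $b,c$ define a pleat in the $(y,z)$-plane with $\delta<0$. Give its vertices $x$-coordinates as follows:

- $p_1=(0,W,0)$ and $p_4=(0,0,0)$.
- At $p_2$ put $a=(1-1/\theta_b)z$. There $0<y<W$ and $c<b=z<0<a$.
- At $p_3$ put $a=(1-1/\theta_c)z$. There $y<0$ and $a<0<c=z$.

Let $w$ be the point where $z=a=f_{G^b}=f_{G^c}$. There $b=(1+1/\theta_b)a$ and $c=(1+1/\theta_c)a$. Since $b$ and $c$ are never both nonnegative, $w$ has $x<0$ and $0<y<W$.

Start with the ridge $z=\min(0,a)$, labelled $F$ and $G$. Remove the half-strip $\{x\ge0,\ 0\le y\le W\}$ and the triangle $p_1p_4w$. Attach half-strips in the positive $x$-direction to $p_1p_2$, $p_2p_3$, $p_3p_4$, labelled $F^b,F^{bc},F^c$. Join the same three segments to $w$ by triangles labelled $G^b,G^{bc},G^c$.

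**Lemma 4.** *The result is a sheet. Its overturned facets are those labelled $F^c$ and $G^c$, and they lie over $\{x\le0\}\cup\{y\le0\}$. Over this set, all six new facets satisfy $z\ge-\theta_b\nu W$.*

*Proof.* The five vertices were defined as the flats of the squares of labels around them. Each of these flats is a single point. We next find the orientations of the triangles.

The hinge $b'=f_{G^b}-a$ vanishes on $p_1w$ and is negative at both $p_4$ and $p_2$. So the triangle $G^b$ lies on the side of the hole and is not overturned.

The hinge $c'=f_{G^c}-a$ vanishes on $p_4w$. It is negative at $p_1$ and positive at $p_3$. So $G^c$ is overturned.

By (2), $f_{G^{bc}}-a$ is a negative multiple of $b'-c'$, so $f_{G^{bc}}(p_4)>0$. Thus $f_{G^{bc}}-f_{G^c}$, which vanishes on $p_3w$, is positive at $p_4$. At $p_2$ it equals $\theta_b(b-a)-\theta_c(c-a)>0$. So $G^{bc}$ and $G^c$ have opposite orientations.

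To prove embeddedness, put $e=p_3-p_4=(x_3,y_3,z_3)$. For each facet with function $f$, consider $z_3-f(p_3)+f(p_4)$.

| Facet | Value |
|---|---|
| $F$ | $z_3>0$ |
| $G$ | $z_3/\theta_c>0$ |
| $F^b$ | $z_3-\nu y_3>0$ |
| $G^b$ | greater than $z_3(1-\theta_b/\theta_c)>0$ |
| $F^{bc}$, $G^{bc}$ | $f(p_4)>0$ |
| $F^c$, $G^c$ | $0$ |

Decrease the last coordinate of $e$ slightly. The value becomes negative exactly on the overturned facets. Projection along the new vector therefore preserves orientation on every facet. It is proper, and it has degree one because far-away points of $G$ are covered once. Hence it is a homeomorphism, and the surface is embedded.

It remains to prove the height bound. The triangle $p_1p_2w$ has $y>0$. Where $x\le0$, it has $z=\theta_b(b-a)\ge-\theta_b\nu W$. In particular, the bound holds at $w$.

On $p_2p_3$, the inequality $y\le0$ implies $z\ge0$. So does $x\le0$, because $a+(1/\theta_c-1)z$ is zero at $p_3$ and positive at $p_2$. Cut the remaining facets by either half-plane. These observations give the bound at every vertex of the resulting pieces, and height is constant along the strips. $\square$

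The bound tends to zero as $\mu\uparrow\nu$, while the pleat stays fixed.

## 5. A surface whose dips have one layer

**Proposition 5.** *There are two sheets $X$ and $\Gamma$ over $\mathbb R^2$, and a polygonal disc $N$, with the following properties. The sheet $\Gamma$ is the graph of a function $g(y)$, with finitely many parallel hinge lines. Put $h=z-g$, and call the part of $\Gamma$ outside $\operatorname{int}N$ the* plate.

1. *$X$ consists of the plate, with its labels, and a disc attached along the boundary of the plate. All labels lie in one cube.*
2. *Every point of $X$ over a hinge line of $\Gamma$ lies in the plate or has $h>0$.*
3. *There are affine functions $m_\pm$ and sets $E_\pm\subset X$, with $E_\pm$ open and closed in $\{h\le0,\ m_\pm>0\}$. Together they contain every point off the plate with $h\le0$. They lie over the two outer open half-planes of $\Gamma$, and avoid the projections of the overturned facets.*
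4. *The plate meets $E_\pm$ in $U_\pm\setminus I_\pm$. Here $U_\pm$ is a disc bounded by an arc of $\partial N$ and a segment $I_\pm\subset\{m_\pm=0\}$ that misses the hinge lines. The closure of $E_\pm$ is $E_\pm\cup I_\pm$.*

*Proof.* The parameters are chosen in this order: $\Lambda$ large, $\mu$ just below $\Lambda$, $\lambda$ large, $\varepsilon$ small, and $L$ large. Until Step 5, "plate" means the unmodified part of $z=0$.

**Step 1: a planar path.** In the $(x,z)$-plane, take the pleat with hinges $x-8$ and $-2x-8$. Its vertices are
$$(8,0),\quad(4,-4),\quad(-8,8),\quad(-4,0).$$
Let $F$ be the label of its middle segment, so that $f_F=-x$. On that segment put a second pleat, with hinges
$$\mu\lambda(x+2),\qquad-(\mu\lambda+2)(x+3).$$
As $\lambda\to\infty$, its vertices tend to $(-2,0),(-2,-1),(-3,1),(-3,0)$, with heights measured from $f_F$. It therefore lies in $z>0$.

Call the resulting path $Y$. Over $x\ge-2$, it is the graph of the function $f$ equal to $-x$ on $[-2,4]$, to $x-8$ on $[4,8]$, and to $0$ beyond. We now modify $Y\times\mathbb R$, using the coordinate $s=\lambda y$.

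**Step 2: a raised strip across the dip.** Insert a thin pleat over $-1\le x\le9$, with
$$\ell=(9-x)/10,\qquad\eta=0.1,\qquad\nu=101.$$
Here $0\le\delta\le9$. The pleat lies in $s\le9.1$ and in $z\ge-904$. By (3), for $s\le0$ and $-1\le x\le9$ the model is the graph of
$$f+\max(0,\ \delta+s-0.1).$$
On $0\le x\le8$ we have $f+\delta=2\ell-f\ge0.2$. So over the strip $-0.06\le s\le0$, every point off the plate has positive height.

**Step 3: raising the overturned part of that pleat.** At $F$, start the transforms by
$$b=\Lambda\bigl(s-20(18-x)\bigr),\qquad c=-(\Lambda+20)s.$$
Let $\lambda\to\infty$, and then let $\Lambda\to\infty$. By (4), flipping across any hinge present over $x>-2$ changes $b$ and $c$ by $O(1)$. Thus at every label $P$ there,
$$b_P/\Lambda\to s-20(18-x),\qquad c_P/\Lambda\to-s,$$
and
$$f_{P^{bc}}-f_P=-\frac{10}{\Lambda+10}(b_P-c_P)\ \longrightarrow\ u:=200(18-x)-20s.$$

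This gives the following model over $x\ge-2$. Over the triangle
$$T=\{x\ge-2,\ 0\le s\le20(18-x)\},$$
add $u$ to all heights and replace each label $P$ by $P^{bc}$. Join this part to the rest by vertical walls over the two sides through the tip $(18,0)$. The wall over $s=0$ has labels $P^c$, and the other wall has labels $P^b$.

The previous model is a single graph near these two sides. The sides cross its edges transversally and miss its vertices. So the new model is embedded and satisfies $(*)$, using $P$ at the foot of a wall and $P^{bc}$ at its other edge. We triangulate the walls using only vertices on these two edges.

For finite $\Lambda$, the walls have limiting $s$-slopes $-\Lambda-20$ and $\Lambda$. Since $u>0$ on the first side and $u<0$ on the second, only the wall over $s=0$ is overturned.

On the pleat of Step 2 inside $T$, we have $u\ge1800-182>904$. Consequently every point off the plate over
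$$\{x\ge-2,\ -0.06\le s\le5(18-x)\}$$
has positive height. This region contains the projections of all facets overturned in Steps 2 and 3. Fix $\Lambda$ so large that these conclusions persist.

**Step 4: ending the new pleat.** Near $x=-2$, use the coordinates $(\zeta,s)=(\lambda(x+2),\lambda y)$. This multiplies all speeds by the same factor, so it leaves (2) unchanged. Measure heights from $f_F$, which tends to $2$ in these coordinates.

As $\lambda\to\infty$, the sheet $Y\times\mathbb R$ becomes the graph of $\max(-1,\min(0,\mu\zeta))$. The hinges of Step 3 become $\Lambda(s-400)$ and $-(\Lambda+20)s$. Apply Lemma 4, with $\mu$ so close to $\Lambda$ that $400\,\theta_b\Lambda<1$.

The removed triangle lies on the sloping facet, and the new facets miss the floor at height $-1$. So this model is embedded. Over $\{\zeta\le0\}\cup\{s\le0\}$, all its actual heights are at least $1$.

Now fix $\lambda$ large. Persistence gives a sheet $X_0$ that equals $Y\times\mathbb R$ outside a compact set. It has two properties.

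- **(A)** Every point over the strip $-0.06\le s\le0$, or over the projection of an overturned facet, lies in the plate or has positive height.
- **(B)** The points off the plate with nonpositive height lie over $\{0\le x\le8\}\cup T$. Their closure meets the plate in two broken lines. One is $\{x=8,\ s\le-0.1\}$. The other is $\{x=8,\ s\ge200\}$, followed by the side of $T$ up to its tip $q_0$.

In (B), and below, the stated positions are those of the models. They hold up to the small perturbation given by persistence.

**Step 5: closing both ends.** Let $\varphi$ be the function (5) on $X_0$ that equals $y$ on the plate. It equals $y$ outside a compact set. Choose sixteen generic levels $y_k$ with $-0.05<\lambda y_k<-0.01$. Add rings at the upper eight, transforming the side $\varphi>y_k$. Add rings at the lower eight, transforming the side $\varphi<y_k$.

In each group take $\kappa$ near $\kappa^\varepsilon$, as in Lemma 3 for the four generators of $Y$. The transformed plane $z=0$ is $\Gamma$. Persistence applies on a fixed large box.

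Beyond that box in the positive direction, put $\bar y=y/L$. By Lemma 3, we can choose $\kappa$ so that the four generators converge to $a_j(x)+\omega_j\bar y$, for any prescribed $\omega$. Here $L\to\infty$ first and then $\varepsilon\to0$. The flip coefficients converge to those of $Y$, and flips are invertible linear operations. So we may instead prescribe the $\bar y$-slopes of the four hinges in Step 1.

Let $x_c\approx-5/2$ be the point where the two hinges of the second pleat agree. Replace each hinge $a$ of the first pleat by $a-\bar y\,a(x_c)$. Replace each hinge $a$ of the second by $a-2\bar y\,a(x_c)$.

In this model, the first pleat contracts toward $(x_c,0)$ by the factor $1-\bar y$. The second contracts on its middle segment by the factor $1-2\bar y$. It stays in the positive, single-layer part of that segment and ends at $\bar y=1/2$. The first pleat ends at a vertex $q_+$ with $\bar y=1$. This model is embedded and satisfies $(*)$. Do the same in the negative direction, ending at $q_-$.

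For small $\varepsilon$ and then large $L$, we obtain the sheet $X$. A slight change of the $\kappa_k$ makes all speeds distinct. Every label arose by successive transforms, so all labels lie in one cube. Each modification replaced a disc by a disc. This proves (1), and (A) gives (2).

**Step 6: the sets $E_\pm$.** Let $I_+$ join $q_0$ to $q_+$. Let $I_-$ join $q_-$ to the point $(x,s)=(8.1,-0.08)$ on the boundary of the pleat of Step 2. Let $m_\pm$ vanish on $I_\pm$ and be positive toward smaller $x$. In the limit we may take
$$m_+=18-x-(18-x_c)\,y/L,\qquad m_-=8.1-x+(8.1-x_c)\,y/L.$$

In the two contracting ends, the nonpositive part off the plate satisfies $x-x_c\le(8-x_c)(1-|\bar y|)$. Combine this with (B). On each side of the raised strip, the closure of the nonpositive part off the plate lies in $\{m_\pm>0\}$, apart from $q_0$ and $q_\pm$.

Likewise, the arc of $\partial N$ that faces $I_\pm$ lies in $\{m_\pm>0\}$, apart from its endpoints. Let $U_\pm$ be the part of the plate between this arc and $I_\pm$. No overturned facet lies over $U_\pm\setminus I_\pm$.

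Let $E_\pm$ consist of $U_\pm\setminus I_\pm$ and the points off the plate with $h\le0$ on the corresponding side of the strip. By (B), these points accumulate on the plate only along the arc. Together with (A), this proves (3) and (4). $\square$

## 6. The three-sphere

Write $\xi=(x,y)$, and add a third horizontal coordinate $v$. From now on $X$ is fixed, and $\lambda,\varepsilon,L$ denote new parameters. Put $s=\lambda v$. We first build a model in the coordinates $(\xi,s,z)$, and then close its ends.

### 6.1. The regions to be pleated

Treat each sign separately and omit it from the notation. Triangulate a large compact part of $X$ so that $h$ and $m$ are affine and do not change sign on any simplex. Let $B$ be the set of points over hinge lines of $\Gamma$ or over projections of overturned facets. Make $B$ and the plate subcomplexes. Multiply $m$ by a small positive constant, so that $m<h$ at every vertex with $h>0$.

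If a point has $m>0$ and $h\le m$, the smallest simplex containing it has a vertex with $m>0$ and $h\le0$. Either all such vertices of that simplex lie in $E$, or none does. Let $\Omega$ be the closure of the set of these points for which they do, and put
$$\delta=2(m-h).$$

Proposition 5 gives the following facts.

- $\Omega$ contains $E$, meets the plate in $U$, and meets $\{m=0\}$ in $I$.
- $\Omega\setminus I$ avoids $B$, since $B$ is a subcomplex disjoint from $E$. So $X$ is a single graph there, and $g$ is affine on $\Omega$.
- $\delta$ is nonnegative on $\Omega$ and vanishes on its boundary. It vanishes at no vertex with $m>0$, so its zero set is transverse to the strata away from $I$.

Put $\eta=\vartheta m$, where $0<\vartheta<1$ is generic. Since $h=0$ on $I$, we have $h\ge-Cm$ on $\Omega$ for some $C$. Choose $\nu$ with $(\nu-1)\vartheta>C$.

### 6.2. The top

Let $n$ be the dimension of the cube containing the labels of $X$. Choose $2n$ positive and $2n$ negative levels $s_k$, widely spaced, inside a much larger interval $[-S,S]$.

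In $X\times[-S,S]$, insert the thin pleats $Z(\delta;1,\nu)$ over both $\Omega_+$ and $\Omega_-$ at every level. Use $\ell=g+m$ and
$$\sigma=s-s_k-\eta.$$

By (3), the point over $s=s_k$ that comes from $\Omega\setminus I$ has height above $\Gamma$ at least
$$\min\{h+(\nu-1)\eta,\ h+\delta-\eta\}>0.\tag{6}$$
The first term is positive by the choice of $\nu$. The second equals $2m-h-\eta\ge m-\eta>0$.

Let $D$ be the union of $N\times[-S,S]$ and the sets
$$\{(\xi,s):\xi\in U_\pm,\ -\delta\le\sigma\le2\delta\},$$
one for each level and sign. These sets are disjoint balls, each attached along a disc, so $D$ is a ball. Write $\partial'D$ for its boundary without the interiors of the two end discs.

Remove the part of the plate lying outside $D$ from the pleated hypersurface, and call the remainder $M^+$. It is PL homeomorphic to $D$ relative to $\partial'D$. This follows from Proposition 5(1), since each pleat replaces a segment by an arc.

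### 6.3. The bottom

Let $K\subset\mathbb R^3$ consist of the planes $s=s_k$ and the products of the hinge lines of $\Gamma$ with the $s$-axis.

*Every point of $M^+$ with $h\le0$ projects into $D$. If it projects into $K\cup\partial'D$, it lies on the graph of $g$ over $\partial'D$.*

Away from $\Omega_\pm$, this follows from Proposition 5(3). Over $\Omega_\pm$, each pleat is confined to $-\delta\le\sigma\le\delta$, and it has only one layer at $\sigma=-\delta$. This proves the assertion about $\partial'D$. The assertion about $K$ follows from (6), because $\Omega_\pm$ avoids the hinge lines of $\Gamma$.

Choose a PL function $\psi\ge0$ on $D$ whose zero set is $D\cap(K\cup\partial'D)$. On $M^+\cap\{h\le0\}$ we then have $-h\le C_0\psi$ for some $C_0$. Let $M^-$ be the graph of $g-(C_0+1)\psi$ over $D$. It meets $M^+$ exactly in the graph of $g$ over $\partial'D$.

Thus $M=M^+\cup M^-$ is an embedded hypersurface. Its boundary consists of two 2-spheres, lying in $s=\pm S$.

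### 6.4. The labels

Give $M^-$ the labels of $\Gamma$. Working outward from $s=0$, at each level $s_k$ first label the two pleats and then add a ring that transforms the outer side. The rings are those of Lemma 3, in the coordinate $v$, for the $n$ generators of $X$ at a label of $\Gamma$. In each direction take $\kappa$ near $\kappa^\varepsilon$.

The hinges of the pleats must be chosen exactly. Let $P$ be the label of the relevant outer half-plane, transformed by the preceding rings. Let $r$ be the hinge of the $k$-th ring at $P$, rescaled so that $r\to s-s_k$.

An endpoint of $I$ may be a vertex of $X$. If so, its flat in $\mathbb R^4$, after the preceding rings, is a line that meets $r=0$ in one point. Choose an affine function $\tilde m\to m$ that vanishes at these points, of which there are at most two. At $P$, start the transforms by
$$b=2\tilde m+(r-\vartheta\tilde m),\qquad c=2\tilde m-\nu(r-\vartheta\tilde m).\tag{7}$$
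These converge to $\delta+\sigma$ and $\delta-\nu\sigma$, as the thin pleat requires.

We verify the hypothesis of persistence as $\varepsilon\to0$ and then $\lambda\to\infty$.

*Points of $M^+$ outside the segments $I\times\{s_k\}$.* By Sections 4.1 and 6.1, only the transversality of the rings remains to be checked. Off the pleats, $\varphi=s$. By (5), on each facet of a pleat the limit of $\varphi-s_k$ has the form
$$\pm\sigma+\eta+\mathrm{const}\cdot\delta.$$
It is therefore nonconstant in the $s$-direction. Along each of the four creases of the pleat it equals $\vartheta m+\mathrm{const}\cdot\delta$. Except for finitely many $\vartheta$, this vanishes identically on no stratum with $m>0$. A slight change of $\vartheta$, with $\nu$ fixed, avoids these values. On $\{\delta=0,\ m>0\}$ the function does not vanish at all. So $(*)$ holds.

*Points of $I\times\{s_k\}$.* The labels lie in the cube at $P$ generated by the ring hinge, $b$, $c$, and at most two hinges of $X$. By (7), the first three vanish exactly on $r=\tilde m=0$. If there is at most one hinge of $X$, the limiting equations are independent, since $I$ is transverse to that edge. If there are two, all five hinges vanish at the point used to choose $\tilde m$. In each case the flat approaches the given point.

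*Points of $M^-$.* Away from $K\cup\partial'D$ only one label occurs. Over $K$ we have $z=g$, and the hinges are mutually transverse, so $(*)$ holds. Over $\partial'D$, the labels are those of the removed plate. They belong to the cubes already considered.

Fix $\lambda$ large and then $\varepsilon$ small. For all $\kappa$ sufficiently close to $\kappa^\varepsilon$, the model $M$ perturbs to a pattern whose two boundary spheres still lie in $s=\pm S$.

### 6.5. The ends

At the positive end, all labels belong to the transformed cube of $X$. By Lemma 3, its generators vanish at $(\xi,v)=(0,L)$ precisely when
$$w_j(\kappa)+\frac1L\Bigl(\frac{a_j(0)}{|a_j|}+\gamma_j(\kappa)\Bigr)=0,\qquad j=1,\dots,n.\tag{8}$$
At $1/L=0$, the point $\kappa^\varepsilon$ solves this system, and the derivative in $\kappa$ has rank $n$. For large $L$, the implicit function theorem gives a solution arbitrarily close to $\kappa^\varepsilon$.

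The flat of the whole cube then contains a point over $(0,L)$. Cone the boundary sphere to this point, keeping its labels. The cone is embedded, and it meets the rest of the pattern only in its base, because that base lies in the hyperplane $s=S$. Do the same at the negative end.

We obtain a closed pattern. It is the double of a ball, namely $D$ with its two end discs coned off, so it is a PL 3-sphere. It has adjacent simplices whose labels are joined by a hinge. Lemma 2 now proves the theorem in $\mathbb R^4$. $\square$

## 7. Hyperbolic and spherical space

Replace the form on affine functions by
$$\langle a,b\rangle_k=\nabla a\cdot\nabla b+k\,a(0)b(0).$$
Its reflections are the reflections of the projective model of curvature $k$. This is the Klein model for $k<0$ and the gnomonic model for $k>0$. In both, geodesic simplices are ordinary simplices.

The pattern just constructed involves finitely many flips. For small $|k|$ their denominators remain nonzero, so Section 2 applies to them, and all the hinges depend smoothly on $k$.

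Keep the generators of $X$ fixed. The equations requiring the transformed generators to vanish at the two cone points have full rank in $\kappa$ at $k=0$, by (8). They can therefore be solved for small $|k|$. Choose the hinges of the last pleats by the same rule (7). Every other flat is defined by independent equations. Persistence thus gives a closed pattern for the form $\langle\cdot,\cdot\rangle_k$.

Equation (1) and the proof of Lemma 2 hold unchanged. We obtain embedded flexible 3-spheres of bounded diameter for all sufficiently small curvatures $k$ of either sign. Rescaling to curvature $\pm1$ multiplies the diameter by $\sqrt{|k|}$. This completes the proof of the theorem. $\square$
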